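# Gan–Gross–Prasad periods, local factors, and multiplicity one in integral families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the restriction of representations from a $p$-adic orthogonal or unitary group to its subgroup of corank one, in families over $\ell$-adic algebras. The prime $\ell\neq p$ need not be banal; it is assumed odd in the orthogonal case. Away from the poles of the central Rankin–Selberg $L$-factor, we prove that taking coinvariants is exact, and that the Ichino–Ikeda integral interpolates to a perfect pairing in every flat admissible family. We also bound the denominators of that integral in arbitrary families. We deduce multiplicity one and an $\varepsilon$-dichotomy modulo $\ell$ away from the same poles.

## 1. Introduction

This paper describes how the local periods of Gan, Gross and Prasad vary in families of representations with integral coefficients.

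Disegni [Di], building on the work of Emerton, Helm and Moss [EH, HM1], interpolated the Rankin–Selberg integrals of $\mathrm{GL}_n$ in families of characteristic zero. His motivation was to define an $\ell$-adic $L$-function as a global period divided by local ones. He notes that the holomorphy and integrality of such a ratio require further work. For these one needs to know that the local period is a unit.

For orthogonal and unitary groups the methods used for $\mathrm{GL}_n$ are not available, since the groups need not be quasi-split and the distinguished representations need not be generic. Moreover, multiplicity one is false modulo $\ell$ in general. We show that outside one explicit closed subset of the integral Bernstein variety, the local theory behaves as well as it possibly could.

We state the results in §1.1. In §1.2 we indicate their use and discuss earlier work.

### 1.1. The results

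Let $F$ be a $p$-adic field with residue field of order $q$. Let $W\subset V$ be non-degenerate quadratic or hermitian spaces with $\dim V=\dim W+1$. Let $G=U(V)\times U(W)$ be the product of their connected isometry groups, and let $H=U(W)$, embedded diagonally. Let $\ell\ne p$ be a prime, odd in the quadratic case, and put $\Lambda=\mathrm{Witt}(\overline{\mathbf F}_\ell)[q^{1/2}]$.

In §2 we call an irreducible representation $\pi_1\boxtimes\pi_2$ of $G$ *resonant* if the tensor product of the Fargues–Scholze parameters of $\pi_1$ and $\pi_2$ has the constituent $|\cdot|^{1/2}$. Equivalently, the semisimple $L$-factor $L_{\rm ss}(s,\pi_1\times\pi_2)$ has a pole at $s=1/2$. The resonant representations are cut out by an ideal $\mathfrak e$ of the integral Bernstein centre. A module is *non-resonant* if $\mathfrak e$ generates the unit ideal on it. For a finitely generated admissible module over a Noetherian ring, this is an open condition that can be checked on the fibres.

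**Main Theorem.** *Let $A$ be a $\Lambda$-algebra and let $\pi$ be a smooth $A[G]$-module.*

1. *If $\pi$ is non-resonant, then $H_i(H,\pi)=0$ for all $i>0$.*
2. *For each $z\in\mathfrak e$ there is an $A$-valued pairing on $\pi_H\times(\pi^\vee)_H$ which interpolates $z\cdot\int_H\langle hv,v'\rangle\,dh$. Over the complex numbers one may also take $z=L_{\rm ss}(1/2)^{-1}$.*
3. *Suppose that $A$ is Noetherian and that $\pi$ is finitely generated, admissible, $A$-flat and non-resonant. Then $\pi_H$ and $(\pi^\vee)_H$ are finite projective $A$-modules, and $\int_H\langle hv,v'\rangle\,dh$ interpolates to a perfect pairing between them.*
4. *If $\pi$ is an irreducible non-resonant representation over $\overline{\mathbf F}_\ell$, then $\dim\pi_H\le1$.*

The ring $A$ may be non-reduced or have $\ell$-torsion. There is no assumption on genericity, on ramification, on $p$, or on the order of $q$ modulo $\ell$.

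After some geometry in §3, we prove part 1 in §4. We first show that the higher homology is bounded. Elements of order $\ell$ could make it unbounded, and we use Feng's modular functoriality to show that they contribute only at resonant parameters. We then show that the homology of a non-resonant induced representation is unchanged by a generic unramified twist, and that after such a twist the top homology vanishes.

Parts 2 and 3 are proved in §5. In §6 we prove part 4, extend it to Bessel models of every corank, and prove the $\varepsilon$-dichotomy modulo odd $\ell$.

Some hypothesis like non-resonance is necessary, as the examples of §6.3 show. At resonant points we prove only part 2. We also do not prove that a non-resonant parameter modulo $\ell$ carries a *unique* distinguished representation; we prove that it carries one on exactly one relevant pure inner form.

### 1.2. Intended applications

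**1.2.1. Integrality of $\ell$-adic $L$-functions.** Suppose that a non-resonant family $\pi$ is a local component of a family of automorphic forms over a Hecke algebra $A$, and that $\pi_H$ has rank one. The global periods give invariant linear forms on $\pi$ and $\pi^\vee$. By Corollary 5.2.2, their product divided by the local period lies in $A$, and it generates the product of the two ideals of global periods. Thus division by the local period introduces no pole and no spurious $\mu$-invariant, and no test vector has to be computed.

**1.2.2. Related works.** Cai and Fan [CaF] proved that local periods are meromorphic in characteristic-zero families, for a large class of strongly tempered varieties.

Over $\mathbf C$, the vanishing of higher Ext groups in branching problems was proposed by Prasad [Pr]. It was proved by Chan and Savin [CS] for generic representations of general linear groups, and by R. Chen [Ch] for tempered representations of classical groups. Arguing on the top non-vanishing degree is an idea from those works. The non-vanishing of the local period on distinguished tempered representations is due to Waldspurger and Beuzart-Plessis; see [BP1] and [SV, §6.4]. For the failure of multiplicity one modulo $\ell$, see [SeV].

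We also borrow the following ideas.

- The enlargement of the spaces in §4.2 comes from [GGP, §15] and [MW].
- The use of the wavefront property in §3.1 comes from [SV, §5].
- The argument on permutation modules in §4.1 follows Broué [Br].
- The use of Tate cohomology follows Treumann–Venkatesh [TV] and Feng [Fe].

We know of no earlier result on these periods that allows non-banal $\ell$ in arbitrary rank.

## 2. The resonant locus

In this section we fix notation, list the results that we quote, and define the ideal $\mathfrak e$.

### 2.1. Groups and representations

Let $E$ be $F$ or a quadratic extension of $F$, and let $c$ generate $\mathrm{Gal}(E/F)$. For a non-degenerate quadratic or hermitian space $V$ over $E$, let $U(V)$ be the group of $F$-points of the identity component of its isometry group. We fix $V=W\perp Ee$ and put
$$G_1=U(V),\qquad G_2=U(W),\qquad G=G_1\times G_2 .$$

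Let $k=\overline{\mathbf F}_\ell$. Let $C$ be an algebraic closure of $\mathrm{Frac}\,\Lambda$, identified with $\mathbf C$ so that $q^{1/2}>0$. A *coefficient field* is an algebraically closed field that is a $\Lambda$-algebra.

Representations are smooth. Induction $I_P$ and the Jacquet functors $r_P$ are normalised, and we use the usual notation $\times$ and $\rtimes$ for induction. Haar measures give open pro-$p$ subgroups volumes in $p^{\mathbf Z}$.

Let $\mathcal H=C_c^\infty(G,\Lambda)$, and let $e_K\in\mathcal H$ be the idempotent of an open pro-$p$ subgroup $K$. Let $\mathfrak Z$ be the Bernstein centre over $\Lambda$, viewed as a ring of distributions. Inversion on $G$ induces an involution $z\mapsto z^\vee$ of $\mathfrak Z$.

We use the following facts.

**(R1)** The category of smooth $\Lambda[G]$-modules is the product of its *depth components*. Each one is the category of modules over a $\Lambda$-flat algebra $\mathcal A$ which is finite over its centre, and this centre is a finitely generated $\Lambda$-algebra. The objects of a depth component are generated by their $K$-invariants, for one suitable $K$. See [Da, Appendix A] and [DHKM, Theorems 1.1, 1.2].

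**(R2)** Over a coefficient field, irreducible representations are admissible and embed in representations induced from irreducible cuspidal ones. Induction and Jacquet functors preserve finite length. The matrix coefficients of a cuspidal representation of a Levi subgroup $M$ are compactly supported on the subgroup $M^0$ where all rational characters have absolute value one. All irreducible cuspidal representations of $\mathrm{GL}_d(E)$ have isomorphic restrictions to the mirabolic subgroup. See [Vi, II.2, II.5, III.1].

**(R3)** Let $\tau,\tau'$ be irreducible cuspidal representations of general linear groups, and let $\chi_t=t^{\,\mathrm{val}\circ\det}$. If $t$ is transcendental over a field of definition of $\tau$ and $\tau'$, then $\tau\chi_t\times\tau'\cong\tau'\times\tau\chi_t$. See [MS, §§2, 5].

### 2.2. Parameters

Fargues and Scholze attach a semisimple parameter $\varphi_\pi$ to each irreducible representation $\pi$ of a connected reductive group over a coefficient field. For $U(V)$ and $\mathrm{GL}_d(E)$, we write $\phi_\pi$ for the semisimple representation of the Weil group $W_E$ obtained from the standard representation of the dual group. For $U(V)$ we have $\phi_\pi^{c,\vee}\cong\phi_\pi$.

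We write $\nu=|\cdot|^{1/2}$ for the character of $W_F$, for its restrictions, and for the character $|\det|_E^{1/2}$. We use the following properties [FS, Theorem I.9.6 and §IX.5].

**(P1)** A conjugation-invariant regular function over $\Lambda$ of finitely many values $\varphi_\pi(\gamma_j)$ is the eigenvalue on $\pi$ of an element of the Bernstein centre. So $\varphi_\pi$ depends only on the character of the centre, and it is compatible with reduction modulo $\ell$.

**(P2)** Parameters are compatible with products, twists, contragredients and parabolic induction. In particular, each constituent $\pi$ of $\tau\rtimes\pi_0$ has $\phi_\pi=\phi_\tau+\phi_{\pi_0}+\phi_\tau^{c,\vee}$.

**(P3)** The trivial representation has parameter $w\mapsto(2\rho)(\nu(w))\rtimes w$, where $2\rho$ is the sum of the positive roots.

For (P3), compatibility with induction, isogenies and restriction of scalars reduces us to division algebras, which are covered by [HKW, Theorem 1.0.3].

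Explicitly, let $n=\dim V$. In the hermitian case, $\phi_{\mathbf 1}$ is a sum of characters $\nu^j$ with $j\equiv n-1 \pmod 2$. In the quadratic case it is a sum of characters $\nu^j$ with $j\equiv n\pmod 2$, together with one further character if $n$ is even.

### 2.3. Resonance

**Definition 2.3.1.** An irreducible representation $\pi_1\boxtimes\pi_2$ of $G$ over a coefficient field is *resonant* if $\nu$ is a Jordan–Hölder constituent of $\phi_{\pi_1}\otimes\phi_{\pi_2}$. Let $\mathfrak e\subset\mathfrak Z$ be the ideal of elements that kill all resonant representations.

By conjugate self-duality, one may replace $\nu$ by $\nu^{-1}$ in the definition. Hence resonance is stable under contragredients, and $\mathfrak e^\vee=\mathfrak e$.

**Lemma 2.3.2.** *For each $x$ in the augmentation ideal of $\Lambda[W_E]$, there is an element $z_x\in\mathfrak e$ which acts on every irreducible $\pi_1\boxtimes\pi_2$ by*
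$$\det(x\mid\phi_{\pi_1}\otimes\phi_{\pi_2}\otimes\nu^{-1}).$$
*If $\pi$ is irreducible and not resonant, then some $z_x$ is non-zero on $\pi$.*

*Proof.* The element exists by (P1). It lies in $\mathfrak e$ because $x$ kills the trivial character.

Let $\pi$ be non-resonant, with coefficient field $\Omega$. By the density theorem, some element of $\Omega[W_E]$ kills the trivial character and acts as the identity on the semisimplification of $\phi_{\pi_1}\otimes\phi_{\pi_2}\otimes\nu^{-1}$. So the determinant is a non-zero polynomial on the space of elements of augmentation zero with that same finite support. The image of $\Lambda$ in $\Omega$ is infinite, so this polynomial is non-zero at some $\Lambda$-point. ∎

**Definition 2.3.3.** A smooth $A[G]$-module $\pi$ is *non-resonant* if $\mathfrak e$ generates the unit ideal in the image $\mathfrak Z(\pi)$ of $A\otimes\mathfrak Z$ in $\mathrm{End}(\pi)$.

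Suppose that $A$ is Noetherian and that $\pi$ is admissible and finitely generated. Then $\mathfrak Z(\pi)$ is a finite $A$-algebra acting faithfully on some $\pi^K$. By Lemma 2.3.2, $\pi$ is then non-resonant if and only if no geometric fibre of $\pi$ has a resonant constituent.

## 3. The Schwartz space of $G/H$

We collect here the two geometric inputs: a contraction property of $G/H$, and the orbit structure on Grassmannians of isotropic subspaces.

### 3.1. Finite generation

Let $X=G/H$, identified with $G_1$ by $(g_1,g_2)\mapsto g_1g_2^{-1}$. Let $\delta_H$ be the Haar measure of $H$, viewed as a distribution on $G$. Put
$$\mathcal S=\mathcal H*\delta_H=C_c^\infty(X,\Lambda),\qquad \mathcal S'=\delta_H*\mathcal H=C_c^\infty(H\backslash G,\Lambda).$$
These are a left and a right $\mathcal H$-module. Inversion exchanges them, and it exchanges the action of $z$ with that of $z^\vee$.

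The derived functors of $\pi\mapsto\pi_H$ on smooth modules are
$$H_i(H,\pi)=\mathrm{Tor}_i^{\mathcal H}(\mathcal S',\pi)=H_i(G,\mathcal S\otimes\pi).$$
They do not depend on the coefficient ring over which $\pi$ is regarded.

**Lemma 3.1.1.** *For each open pro-$p$ subgroup $K\subset G$ there is another one, $K'$, such that every coset in $H\backslash G$ has a representative $g$ with $K'g\subset HgK$. Consequently:*

1. *The depth components of $\mathcal S'$ and $\mathcal S$ are finitely generated.*
2. *If $\Phi$ is a function on $H\backslash G/K$ and $e_{K'}*\Phi$ has compact support in $G$, then $\Phi\in\mathcal S'$.*

*Proof.* We use the relative Cartan decomposition, [BP2, Proposition 6.6.1] for unitary groups and [Lu, §2.3] for orthogonal groups. It says that
$$G=HA^+\omega,$$
where $\omega$ is compact and $A^+$ is as follows. There is a minimal parabolic subgroup $B$ with $HB$ open in $G$. The set $A^+$ consists of those $a$ in the split centre of a Levi factor of $B$ for which $b\mapsto a^{-1}ba$ does not expand the unipotent radical.

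The subgroup $J=\bigcap_{y\in\omega}yKy^{-1}$ is open. Choose a compact open subgroup $J_B\subset B$ with $a^{-1}J_Ba\subset J$ for all $a\in A^+$. Then $HJ_B$ is a neighbourhood of $1$, so it contains an open pro-$p$ subgroup $K'$. For $g=ay$ with $a\in A^+$ and $y\in\omega$, we have
$$K'g\subset HJ_Bay\subset HaJy\subset HgK.$$

For such $g$ we get $\delta_H*\delta_g*e_K=\delta_H*e_{K'}*\delta_g*e_K$. So $\mathcal S'*e_K$ lies in the submodule generated by $\delta_H*e_{K'}$, and (R1) gives part 1. We also get $\Phi(g)=(e_{K'}*\Phi)(g)$, which gives part 2. ∎

### 3.2. Restriction of induced representations

Let $Y\subset V$ be totally isotropic of dimension $d\geq1$. Let $P=MN\subset G_1$ be its stabiliser, with $M=\mathrm{GL}(Y)\times U(V_0)$. Put
$$X_Y=\{x\in G_1:\langle xe,Y\rangle\ne0\}.$$
This is an open set, stable under $P\times G_2$. For a representation $\Sigma$ of $M$, let $I^{\rm op}(\Sigma)\subset I_P(\Sigma)$ be the $G_2$-submodule of functions supported in $X_Y$.

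**Lemma 3.2.1.**

1. *Up to isomorphism, $I^{\rm op}(\Sigma)$ depends only on the restriction of $\Sigma$ to $\mathrm{Mir}\times U(V_0)$, where $\mathrm{Mir}\subset \mathrm{GL}(Y)$ is a mirabolic subgroup.*
2. *The quotient $I_P(\Sigma)/I^{\rm op}(\Sigma)$ is, functorially in $\Sigma$, a finite direct sum of representations $I_Q(\nu\Sigma|_{M_Q})$. Here $Q\subset G_2$ is parabolic with Levi factor $M_Q=\mathrm{GL}(Y)\times U(W_0)$, and $W_0\subset V_0$ has codimension one.*

*Proof.* By Witt's theorem, $G_2$ has finitely many orbits on $P\backslash G_1$. Those in $X_Y$ are open and the others are closed.

If $x\in X_Y$, then $P\cap xG_2x^{-1}$ preserves the non-zero linear form $\langle\cdot,xe\rangle$ on $Y$. So its image in $\mathrm{GL}(Y)$ lies in a mirabolic subgroup. This proves part 1.

On a closed orbit we may assume after conjugation that $Y\subset W$. The stabiliser is then the parabolic subgroup $Q=P\cap G_2$, whose unipotent radical lies in $N$. On $\mathrm{GL}(Y)$ we have $\delta_P=|\det|_E^{\,n-d-\epsilon}$, where $n=\dim V$ and $\epsilon$ is $1$ in the quadratic case and $0$ in the hermitian case. The same formula with $n-1$ in place of $n$ gives $\delta_Q$. Hence $\delta_P^{1/2}\delta_Q^{-1/2}=\nu$, which proves part 2. ∎

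## 4. Exactness in families

In this section we prove part 1 of the Main Theorem. We first bound the degrees in which homology can occur, and then show that the top degree is zero.

### 4.1. Elements of order $\ell$

Let $s\in G$ have order $\ell$, let $L$ be its centraliser, and put $\mathrm N=1+s+\dots+s^{\ell-1}$. For a $k[G]$-module $\mathcal M$, the Tate cohomology
$$T(\mathcal M)=\mathcal M^s/\mathrm N\mathcal M$$
is a representation of $L$. The functor $T$ is half exact.

We use the following theorem of Feng [Fe, Theorem 1.3.1, Theorem 9.1.1 and §7]. See also [CoF, §§1.4, 4].

**(P4)** Suppose that $s$ is non-central and that $L$ is connected. Then there is an $L$-homomorphism ${}^L\psi:{}^LL\to{}^LG$ over $k$ with the following property. If $\Pi$ is an irreducible representation of $G$ over $k$ and $\sigma$ is an irreducible subquotient of $T(\Pi)$, then the parameter of the Frobenius twist of $\Pi$ is $({}^L\psi\circ\varphi_\sigma)^{\rm ss}$. On dual maximal tori, ${}^L\psi$ is dual to the norm map of the automorphism $\mathrm{Int}(s)$, so it is $t\mapsto t^\ell$.

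**Proposition 4.1.1.** *Let $z\in\mathfrak e$, and let $f\in\mathcal S_k=\mathcal S\otimes k$ be fixed by $s$. Then $z^mf$ vanishes on $X^s$ for all large $m$.*

*Proof.* The group $\langle s\rangle$ acts freely on $X\smallsetminus X^s$. Hence restriction identifies $T(\mathcal S_k)$ with $C_c^\infty(X^s,k)$. We must show that $T(\mathcal S_k)[1/z]=0$. We may assume that $X^s\neq\emptyset$, and after conjugation that $s\in H$.

*Step 1: the fixed points.* Let $W'=(1-s)W\neq0$, and let $U'$ be the centraliser of $s$ in the isometry group of $W'$. It is a product of restrictions of scalars of unitary and general linear groups. In the quadratic case this uses that $\ell$ is odd. We have $L=L_1\times L_2$, where
$$L_1=U(V^s)\times U',\qquad L_2=U(W^s)\times U'.$$
So $L$ is connected. The element $s$ is not central in $G_1$, since it fixes $e$ and is non-trivial.

We also have $X^s=L_1$. The two copies of $U'$ act on it by left and right translation. Therefore an element $y$ of the Bernstein centre of the first copy acts on $C_c^\infty(X^s,k)$ as the element $y^\vee$ for the second copy does.

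Let $\sigma$ be an irreducible subquotient of $C_c^\infty(X^s,k)$, and let $\tau_1,\tau_2$ be its components on the two copies of $U'$. By (P1),
$$\varphi_{\tau_1}=\varphi_{\tau_2^\vee}.\tag{4.1}$$

*Step 2: passage to an irreducible representation.* Suppose that $T(\mathcal S_k)[1/z]\ne0$. Then there are a depth component $\mathcal M$ of $\mathcal S_k$, an open pro-$p$ subgroup $K$ normalised by $s$, and an $s$-invariant $f\in\mathcal M^K$ whose class in $\mathcal M^K/\mathrm N\mathcal M^K$ is killed by no power of $z$.

By (R1) and Lemma 3.1.1, this quotient is a finite module over the centre of the depth component, which is a finitely generated $\Lambda$-algebra. So there is a maximal ideal $\mathfrak m$ which contains the annihilator of the class of $f$ and does not contain $z$. By Krull's intersection theorem, $f\notin\mathrm N\mathcal M^K+\mathfrak m^j\mathcal M^K$ for some $j$. Applying $e_K$ shows that $f\notin\mathrm N\mathcal M+\mathfrak m^j\mathcal M$.

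Thus the map $T(\mathcal M)\to T(\mathcal M/\mathfrak m^j\mathcal M)$ is non-zero. Let $\sigma$ be an irreducible subquotient of its image. The module $\mathcal M/\mathfrak m^j\mathcal M$ has finite length and $T$ is half exact. Hence $\sigma$ is a subquotient of $T(\Pi)$ for some constituent $\Pi=\Pi_1\boxtimes\Pi_2$ of that module.

Now $z$ is non-zero on $\Pi$, and $\sigma$ satisfies (4.1). We shall show that $\Pi$ is resonant, which is a contradiction.

*Step 3: the parameter of $\Pi$.* Compose ${}^L\psi$ with the standard representation of $\hat G_i$, semisimplify, and undo the Frobenius twist. The last operation may introduce a fixed unramified quadratic twist, coming from the choice of $q^{1/2}$. We obtain semisimple representations $r_i$ of $\hat L\rtimes W_E$, independent of $\Pi$ and $\sigma$, such that
$$\phi_{\Pi_i}=(r_i\circ\varphi_\sigma)^{\rm ss}.\tag{4.2}$$

By (P4), $r_i|_{\hat L}$ has the same weights as the restriction of the standard representation to the Levi subgroup $\hat L_i\subset\hat G_i$. It therefore has the same constituents. Among them, each with multiplicity one, are the representations $\mathrm{std}_\zeta$. Here $\zeta\ne1$ runs through the eigenvalues of $s$, and $\mathrm{std}_\zeta$ is the standard representation of the general linear factor of $\hat U'$ attached to the $\zeta$-eigenspace.

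Fix such a $\zeta$, of multiplicity $b$, and put $E'=E(\zeta)$. The stabiliser of $\mathrm{std}_\zeta$ in $W_E$ is $W_{E'}$. By Schur's lemma there are characters $\eta_i$ of $W_{E'}$ such that
$$r_i\supset\mathrm{Ind}_{\hat L\rtimes W_{E'}}^{\hat L\rtimes W_E}(\mathrm{std}_\zeta\otimes\eta_i).\tag{4.3}$$

To compute $\eta_i$, apply (4.2) to the trivial representations of $G$ and $L$. Since $\zeta\in E'$, the residue cardinality of $E'$ is $1$ modulo $\ell$, so $\nu^2=1$ on $W_{E'}$. By (P3), the character $\eta_i\nu^{b-1}$ occurs in $\phi_{\mathbf 1_{G_i}}|_{W_{E'}}$. Put $n_1=\dim V$ and $n_2=\dim W$. The description of $\phi_{\mathbf 1}$ in §2.2 gives
$$\eta_i\nu^{b-1}=\nu^{n_i-1}\ \text{ (hermitian case)},\qquad \eta_i\nu^{b-1}=\nu^{n_i}\ \text{ (quadratic case)}.$$

The case of a quadratic space of even dimension needs a word, because of the extra character in $\phi_{\mathbf 1}$. There $\mathrm{std}_\zeta$ and its dual $\mathrm{std}_{\zeta^{-1}}$ are distinct summands of $r_i$. They contribute $\eta_i\nu^{b-1}$ and its inverse to $\phi_{\mathbf 1}|_{W_{E'}}$. All but at most one of the characters in that sum are trivial, so $\eta_i\nu^{b-1}=1$, as claimed.

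Since $n_1=n_2+1$, in all cases we get $\eta_1\eta_2=\nu$.

By (4.1) and (P2), the representations $\mathrm{std}_\zeta\circ\varphi_{\tau_1}$ and $\mathrm{std}_\zeta\circ\varphi_{\tau_2}$ of $W_{E'}$ are dual to each other up to semisimplification. So their tensor product has a trivial constituent. By (4.2), (4.3) and Mackey's formula, $\phi_{\Pi_1}\otimes\phi_{\Pi_2}$ contains every constituent of $\mathrm{Ind}_{W_{E'}}^{W_E}\nu$. One of these is $\nu$, so $\Pi$ is resonant. ∎

**Corollary 4.1.2.** *Let $\pi$ be irreducible and non-resonant over $k$ or $C$. Then $H_i(H,\pi)=0$ whenever $i$ exceeds the dimension of the extended building of $G$.*

*Proof.* Choose $z\in\mathfrak e$ such that $z^\vee$ is non-zero on $\pi$. The action of $z^\vee$ on $H_i(G,\mathcal S\otimes\pi)$ through $\pi$ agrees with the action of $z$ through $\mathcal S$. Hence
$$H_i(H,\pi)=H_i(G,\mathcal S[1/z]\otimes\pi).$$

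By the chain complex of the building, it suffices to show that $\mathcal S[1/z]\otimes\pi$ has no higher homology for any compact open subgroup. This is clear over $C$. Over $k$, we may replace the compact open subgroup by a Sylow $\ell$-subgroup $D$, which is finite. Put $\mathcal M=\mathcal S_k[1/z]$.

*Claim.* If $1\ne R\subset D$ is a subgroup, then every element of $\mathcal M^R$ is a sum of traces from proper subgroups of $R$.

Write the element as $z^{-m}f$ with $f\in\mathcal S_k$. After increasing $m$, we may assume that $f$ is $R$-invariant. By Proposition 4.1.1, applied to an element of order $\ell$ in $R$, we may also assume that $f$ vanishes on $X^R$.

By compactness, there is an open pro-$p$ subgroup $K$, normalised by $D$ and fixing $f$, such that no $K$-orbit in the support of $f$ is stable under $R$. Then $f$ is a linear combination of sums of characteristic functions of $K$-orbits, each sum taken over one $R$-orbit. Each such sum is a trace from a proper subgroup. This proves the claim.

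The claim says that every map $k[D/R]\to\mathcal M$ factors through a finite sum of modules $k[D/R']$ with $R'\subsetneq R$. Iterating, every map from a finite permutation module to $\mathcal M$ factors through a free $k[D]$-module.

Now $\mathcal S_k$ is an increasing union of finite permutation $D$-modules. So every class in $H_j(D,\mathcal M\otimes\pi)$ comes from a finite permutation module, and hence from a free one. For $j>0$ the class is therefore zero. ∎

### 4.2. Unramified twists

We keep the notation of §3.2 and work over a coefficient field.

**Lemma 4.2.1.** *Let $\tau$ be an irreducible representation of $\mathrm{GL}(Y)$, let $\pi_0$ be a representation of $U(V_0)$, and let $\pi_2$ be a representation of $G_2$ of finite length. Suppose that $\nu^{-1}$ does not occur in $\phi_\tau\otimes\phi_\rho$ for any constituent $\rho$ of $\pi_2$. Then*
$$H_*(H,(\tau\rtimes\pi_0)\otimes\pi_2)=H_*(H,I^{\rm op}(\tau\boxtimes\pi_0)\otimes\pi_2).$$

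*Proof.* We may assume that $\pi_2=\rho$ is irreducible. By Lemma 3.2.1 and Shapiro's lemma, each closed orbit contributes
$$H_*(M_Q,(\nu\tau\boxtimes\pi_0)\otimes r_Q\rho).$$

Decompose $r_Q\rho$ into generalised eigenspaces for the Bernstein centre of $\mathrm{GL}(Y)$. Only the eigenspace for the character of $(\nu\tau)^\vee$ can contribute.

If that eigenspace is non-zero, it has an irreducible quotient $\tau'\boxtimes\rho_0$, and $\phi_{\tau'}=\nu^{-1}\phi_\tau^\vee$ by (P1). Then $\rho$ embeds in $\tau'\rtimes\rho_0$. By (P2), $\nu^{-1}$ occurs in $\phi_\tau\otimes\phi_\rho$, contrary to the hypothesis. ∎

Let $M\subset G$ now be any Levi subgroup, and let $\Omega$ be a coefficient field. The *generic* unramified character of $M$ is the tautological character with values in an algebraic closure of $\mathrm{Frac}\,\Omega[M/M^0]$. We write $I$ for induction from a fixed parabolic subgroup with Levi factor $M$.

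**Proposition 4.2.2.** *Let $\sigma$ be an irreducible cuspidal representation of $M$ over $\Omega$ such that $I(\sigma)$ is non-resonant. Let $\chi$ be the generic unramified character. Then for all $i$,*
$$\dim H_i(H,I(\sigma))=\dim H_i(H,I(\sigma\chi)).$$

*Proof.* Homology commutes with extension of the coefficient field, so we may adjoin transcendentals freely. Write $I(\sigma)=\pi_1\boxtimes\pi_2$ with
$$\pi_1=\tau_1\times\dots\times\tau_a\rtimes\sigma_1,\qquad\pi_2=\tau'_1\times\dots\times\tau'_b\rtimes\sigma_2,$$
where all the factors are cuspidal. A split $\mathrm{SO}_2$ is counted as a factor $\mathrm{GL}_1$. Twisting by $\chi$ means twisting the $\tau_j$ and $\tau'_j$ by characters $\chi_t$, with algebraically independent parameters $t$.

*Twisting in the larger group.* Lemma 4.2.1 applies to $\tau_1$, by non-resonance. It also applies to $\tau_1\chi_t$, because $t$ is transcendental. By (R2) and Lemma 3.2.1(1), the two modules $I^{\rm op}$ are isomorphic. So replacing $\tau_1$ by $\tau_1\chi_t$ does not change the homology.

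By (R3), we may move $\tau_1\chi_t$ past $\tau_2,\dots,\tau_a$, and then repeat the argument with $\tau_2$. After $a$ steps all the $\tau_j$ are twisted and are back in their original order. The resulting representation is still non-resonant.

*Twisting in the smaller group.* We may assume that $b\ge1$, so that $\dim V\geq2$. Put $V^+=V\perp Ee'$ with $\langle e',e'\rangle=-\langle e,e\rangle$. The stabiliser in $U(V^+)$ of the isotropic line $E(e+e')$ has Levi factor $E^\times\times U(W)$.

The group $U(V)$ acts transitively on the isotropic lines of $V^+$ not contained in $V$. The stabiliser of $E(e+e')$ is $U(W)$, which acts trivially on that line. Hence
$$I^{\rm op}(\chi_u\boxtimes\pi_2)=\text{c-Ind}_{U(W)}^{U(V)}\pi_2 .$$
For a new transcendental $u$, Lemma 4.2.1 for the pair $V\subset V^+$ and Shapiro's lemma give
$$H_*(U(W),\pi_1\otimes\pi_2)\cong H_*(U(V),(\chi_u\rtimes\pi_2)\otimes\pi_1).\tag{4.4}$$

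The representation on the right is non-resonant for the pair $V\subset V^+$, and the $\tau'_j$ now belong to the larger group. By the first part of the proof, we may twist them, together with $\chi_u$, by independent transcendentals. Applying (4.4) again, to the twisted data, finishes the proof. ∎

### 4.3. The exactness theorem

**Theorem 4.3.1.** *Let $z\in\mathfrak e$. Each depth component of $\mathcal S'[1/z]$, and of $\mathcal S[1/z]$, is a finitely generated projective module over the corresponding algebra $\mathcal A[1/z]$.*

*If $A$ is any $\Lambda$-algebra and $\pi$ is a non-resonant smooth $A[G]$-module, then $H_i(H,\pi)=0$ for all $i>0$.*

*Proof.* Let $d\geq0$ be minimal such that $H_i(H,\pi)=0$ for all $i>d$ and all irreducible non-resonant $\pi$ over $k$ or $C$. It exists by Corollary 4.1.2.

Over an algebra that is finite over a Noetherian centre, the flat dimension of a finite module can be tested on simple modules. Let $z\in\mathfrak e$. A simple $\mathcal A[1/z]$-module is finite-dimensional over $k$ or over $\mathrm{Frac}\,\Lambda$. After extension of scalars to $k$ or $C$, its constituents are non-resonant. By Lemma 3.1.1, $\mathcal S'[1/z]$ therefore has flat dimension at most $d$. In particular, $H_d(H,-)$ is left exact on the modules on which $z$ is invertible.

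Suppose that $d>0$. Choose an irreducible non-resonant $\pi$ over $\Omega\in\{k,C\}$ with $H_d(H,\pi)\ne0$. Embed it in $I(\sigma)$, where $\sigma$ is an irreducible cuspidal representation of the Levi factor $M$ of a parabolic subgroup $MN$.

Choose $z=z_x$ as in Lemma 2.3.2, non-zero on $\pi$. By (P2), $z$ is invertible on $I(\sigma)$. It is also invertible on $I(\sigma\chi)$ for the generic character $\chi$, since its eigenvalue is a Laurent polynomial in the twisting variables which is non-zero at the trivial character. Left exactness gives $H_d(H,I(\sigma))\ne0$. By Proposition 4.2.2,
$$H_d(H,I(\sigma\chi))\ne0.\tag{4.5}$$

Now put $\tilde\sigma=\sigma\otimes\Omega[M/M^0]=\text{c-Ind}_{M^0}^M\sigma$. By (R2), matrix coefficients embed $\tilde\sigma$ in a finite sum of copies of $C_c^\infty(M,\Omega)$. Hence $I(\tilde\sigma)$ embeds in a finite sum of copies of $C_c^\infty(G/N,\Omega)$.

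The last module is flat over $\mathcal H\otimes\Omega$, because tensoring with it is the exact functor of $N$-coinvariants. So its $H_d$ vanishes. By left exactness, $H_d(H,I(\tilde\sigma))[1/z]=0$. Tensoring with an algebraic closure of $\mathrm{Frac}\,\Omega[M/M^0]$ gives $H_d(H,I(\sigma\chi))=0$. This contradicts (4.5).

Thus $d=0$, and each depth component of $\mathcal S'[1/z]$ is finite and flat, hence projective. The statement for $\mathcal S$ follows by inversion, since $\mathfrak e^\vee=\mathfrak e$.

Finally, let $\pi$ be non-resonant and let $i>0$. The $\mathfrak Z(\pi)$-module $H_i(H,\pi)$ vanishes after inverting any element of $\mathfrak e$. These elements generate the unit ideal, so it is zero. ∎

## 5. Local periods in families

For an irreducible tempered complex representation $\pi$, the integral
$$\int_H\langle hv,v'\rangle\,dh,\qquad v\in\pi,\ v'\in\pi^\vee,\tag{5.1}$$
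converges absolutely [II, Ha]. In this section we interpolate it, and we prove parts 2 and 3 of the Main Theorem.

### 5.1. Interpolation

**Theorem 5.1.1.** *Let $R$ be $\Lambda$ or $C$. Let $z$ be an element of the Bernstein centre over $R$ which kills all resonant representations over $C$. Then $f_1*\delta_H*z*f_2$ has compact support for all $f_1,f_2\in\mathcal H\otimes R$.*

The theorem applies to every $z\in\mathfrak e$. Over $C$ it also applies to $z=L_{\rm ss}(1/2)^{-1}$, which is a regular function on the Bernstein variety by (P2).

*Proof.* We may assume that $R=C$. The function in question is a matrix coefficient of $\mathcal S_C$ for the pairing $\langle f,f'\rangle=\int_Xff'$. So we must show that $g\mapsto\langle g\,zf,f'\rangle$ has compact support, for all $f,f'\in\mathcal S_C$.

*Step 1.* Let $Y$ and $P=MN$ be as in §3.2. We claim that
$$zf=f^\circ+\sum_j(n_j-1)f_j,\qquad f^\circ\in C_c^\infty(X_Y),\quad n_j\in N,\quad f_j\in\mathcal S_C.\tag{5.2}$$

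Consider the map which sends $f$ to the function
$$x\longmapsto\Big(m\mapsto\delta_P(m)^{-1/2}\int_Nf(nmx)\,dn\Big).$$
It identifies the $M\times G_2$-module $r_P\mathcal S_C$ with $I_P(C_c^\infty(M))$, and it sends $C_c^\infty(X_Y)$ onto $I^{\rm op}(C_c^\infty(M))$. By Lemma 3.2.1, it therefore suffices to show that $z$ kills each $I_Q(\nu\,C_c^\infty(M))$.

By the compatibility of the centre with induction and Jacquet functors [BDK, §2.4], $z$ acts there through an element $z'$ of the centre of $M\times M_Q$. On an irreducible representation, $z'$ has the eigenvalue that $z$ has on its induction to $G$.

As a representation of $M\times M_Q$, the module $\nu\,C_c^\infty(M)$ is a quotient of
$$\nu\,C_c^\infty(\mathrm{GL}(Y))\otimes C_c^\infty(U(V_0)\times U(W_0)).$$
Irreducible representations separate the elements of a complex Hecke algebra. So the displayed module embeds in a product of irreducible representations of the form
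$$(\tau\boxtimes\pi_0)\boxtimes(\nu\tau^\vee\boxtimes\pi_0').$$
By (P2), each of these induces to a representation with resonant constituents. Hence $z'$ kills all of them, and (5.2) follows.

*Step 2.* We use the Cartan decomposition of $G_1$. After replacing $f$ and $f'$ by finitely many translates, it suffices to consider $g=(a,g_2)$ with $g_2\in G_2$ arbitrary and $a$ of the following form. In one of finitely many Witt bases of $V$, with maximal isotropic family $y_1,\dots,y_m$, the element $a$ is diagonal and trivial on the anisotropic part, and
$$ay_i=t_iy_i,\qquad t_i\in F^\times,\qquad |t_1|\le\dots\le|t_m|\le1.$$
Put $t_{m+1}=1$.

Fix $d\le m$, let $Y=\langle y_1,\dots,y_d\rangle$, and decompose $zf$ as in (5.2). Suppose that $|t_d/t_{d+1}|$ is small. Then each $an_ja^{-1}$ fixes $f'$, so the terms $(n_j-1)f_j$ contribute nothing to $\langle g\,zf,f'\rangle$.

If $\langle gf^\circ,f'\rangle\ne0$, then $axg_2^{-1}\in\mathrm{supp}\,f'$ for some $x\in\mathrm{supp}\,f^\circ$. Since $g_2$ fixes $e$, the vector $axe$ lies in a fixed compact subset of $V$. On the other hand, $\max_{i\le d}|\langle xe,y_i\rangle|$ is bounded below on $\mathrm{supp}\,f^\circ$, and for $i\le d$ we have
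$$\langle axe,y_i\rangle=t_i^{-1}\langle xe,y_i\rangle,\qquad |t_i|\le|t_d/t_{d+1}|.$$
These facts are incompatible once $|t_d/t_{d+1}|$ is small enough.

So on the support of the matrix coefficient all the ratios $|t_d/t_{d+1}|$ are bounded below, and $a$ is bounded. The condition that $a(\mathrm{supp}\,zf)g_2^{-1}$ meets $\mathrm{supp}\,f'$ then bounds $g_2$. ∎

Let $z$ be as in the theorem, let $A$ be an $R$-algebra, and let $\pi$ be any smooth $A[G]$-module, with smooth $A$-linear dual $\pi^\vee$. For $v\in\pi$ and $v'\in\pi^\vee$ fixed by an open pro-$p$ subgroup $K$, define
$$\alpha_z(v,v')=\langle\pi(e_K*\delta_H*z*e_K)v,\ v'\rangle\in A.$$

**Corollary 5.1.2.** *The form $\alpha_z$ is independent of $K$, commutes with base change, and factors through $\pi_H\times(\pi^\vee)_H$. It satisfies $\alpha_z(z'v,v')=\alpha_{zz'}(v,v')$ for $z'$ in the centre. If $\pi$ is irreducible and tempered over $\mathbf C$, then $\alpha_z$ is $z(\pi)$ times the integral (5.1).*

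*Proof.* The formal properties hold because $z$ is central and $\delta_H$ is invariant under $H\times H$.

For the last statement, write $z*e_K$ as a finite sum $\sum_j c_j\,\delta_{g_j}*e_K$. By the absolute convergence of (5.1), we may integrate the matrix coefficient term by term. This gives
$$\alpha_z(v,v')=\sum_jc_j\int_H\langle hg_jv,v'\rangle\,dh=\int_H\langle h\,zv,v'\rangle\,dh.$$
∎

### 5.2. Perfectness

Let $A$ be a Noetherian $\Lambda$-algebra. By a *family* over $A$ we mean a finitely generated smooth $A[G]$-module $\pi$ such that $\pi^K$ is a finite projective $A$-module for every open pro-$p$ subgroup $K$. Then $\pi^\vee$ is a family and $\pi^{\vee\vee}=\pi$. If $\pi$ is non-resonant, so is $\pi^\vee$.

**Theorem 5.2.1.** *Let $\pi$ be a non-resonant family over $A$.*

1. *The $A$-modules $\pi_H$ and $(\pi^\vee)_H$ are finite and projective.*
2. *There is a unique bilinear form $\alpha:\pi_H\times(\pi^\vee)_H\to A$ such that $\alpha(zv,v')=\alpha_z(v,v')$ for all $z\in\mathfrak e$. It commutes with base change, and it specialises to (5.1) at every complex point with irreducible tempered fibre.*
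3. *The form $\alpha$ is perfect.*

*Proof.* (1) Only finitely many depth components of $\pi$ are non-zero. So $\pi_H$ is finite over $A$, by Lemma 3.1.1.

For every $A$-module $\mathcal N$, the module $\pi\otimes_A\mathcal N$ is non-resonant, and its coinvariants are $\pi_H\otimes_A\mathcal N$. By Theorem 4.3.1 and the flatness of $\pi$, this is an exact functor of $\mathcal N$. Hence $\pi_H$ is flat, and so projective. The same argument applies to $\pi^\vee$.

(2) Write $1=\sum_jc_jz_j$ in $\mathfrak Z(\pi)$, with $z_j\in\mathfrak e$. Then
$$\alpha(v,v')=\sum_j\alpha_{z_j}(c_jv,v')$$
is the only possible definition. It has the required properties by Corollary 5.1.2.

(3) Let $\mathcal S^*$ be the space of functions $\Phi$ on $H\backslash G$, right invariant under some open subgroup, such that $f*\Phi\in\mathcal H$ for all $f\in\mathcal H$. Such a $\Phi$ defines a $G$-map $\mathcal S\to\mathcal H$ by $f*\delta_H\mapsto f*\Phi$.

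Every $\mathcal H$-linear map $\mathcal H\to\mathcal H$ is right convolution by a distribution. Hence this construction identifies $\mathcal S^*$ with the smooth part of $\mathrm{Hom}_G(\mathcal S,\mathcal H)$.

For $z\in\mathfrak e$, Theorem 5.1.1 and Lemma 3.1.1(2) give
$$z\mathcal S'\subset\mathcal S^*\subset\mathcal S'.\tag{5.3}$$
Consider the maps
$$\pi_H=\mathcal S'\otimes_{\mathcal H}\pi\xrightarrow{\ z\ }\mathcal S^*\otimes_{\mathcal H}\pi\longrightarrow\mathrm{Hom}_G(\mathcal S,\pi)=\mathrm{Hom}_A((\pi^\vee)_H,A).$$
The last equality is Frobenius reciprocity together with $\pi=\pi^{\vee\vee}$. By the definitions, the composite is the map induced by $\alpha_z$.

After inverting $z$, the first map is an isomorphism by (5.3). So is the second, because each depth component of $\mathcal S[1/z]$ is finitely generated and projective by Theorem 4.3.1.

Therefore the $\mathfrak Z(\pi)$-linear map $\pi_H\to\mathrm{Hom}_A((\pi^\vee)_H,A)$ induced by $\alpha$ becomes an isomorphism after inverting any $z_j$. Since the $z_j$ generate the unit ideal, it is an isomorphism. ∎

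**Corollary 5.2.2.** *Suppose moreover that $\pi_H$ has rank one. Let $\lambda:\pi\to A$ and $\lambda':\pi^\vee\to A$ be $H$-invariant linear forms. Then there is a unique $\mathcal L\in A$ such that*
$$\lambda(v)\lambda'(v')=\mathcal L\cdot\alpha(v,v')\quad\text{for all }v,v'.$$
*It generates the ideal $\lambda(\pi)\lambda'(\pi^\vee)$.*

*Proof.* The form $\alpha$ identifies $\pi_H\otimes_A(\pi^\vee)_H$ with $A$. ∎

## 6. Representations modulo $\ell$

We now specialise to irreducible representations over $k$. We call $\pi$ *distinguished* if $\pi_H\ne0$. An irreducible representation over $C$ is *integral* if it has an admissible stable lattice over a finite extension of $\Lambda$.

### 6.1. Multiplicity one

The following lemma holds for any reductive group.

**Lemma 6.1.1.** *Every irreducible representation $\bar\pi$ over $k$ is a constituent of the reduction of an integral irreducible representation over $C$.*

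*Proof.* Complete the algebra $\mathcal A$ of (R1) at the maximal ideal of its centre defined by $\bar\pi$. Let $\hat Z$ be the completed centre, and let $\mathcal P$ be the projective cover of $\bar\pi$.

The module $\mathcal P$ is finite over $\hat Z$, non-zero and $\ell$-torsion-free. So its support contains a prime $\mathfrak p$ such that $\hat Z/\mathfrak p$ is finite and flat over $\Lambda$. The maximal torsion-free quotient of $\mathcal P/\mathfrak p\mathcal P$ is a non-zero lattice. Like every non-zero quotient of $\mathcal P$, it surjects onto $\bar\pi$. Now apply the Brauer–Nesbitt principle. ∎

**Theorem 6.1.2.**

1. *Let $\pi$ be an integral irreducible representation over $C$ with non-resonant reduction. If $\pi$ is distinguished, then exactly one constituent of its reduction is distinguished, and that constituent occurs once. Otherwise no constituent is distinguished.*
2. *If $\bar\pi$ is irreducible and non-resonant over $k$, then $\dim\bar\pi_H\le1$. If $\bar\pi$ is distinguished, then so is $\bar\pi^\vee$, and $\alpha\neq0$.*

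*Proof.* A lattice in $\pi$ is a non-resonant family, so its coinvariants are free by Theorem 5.2.1. By Theorem 4.3.1, taking coinvariants is exact on subquotients of the reduction. Hence
$$\dim\pi_H=\sum_{\bar\rho}\dim\bar\rho_H,$$
where $\bar\rho$ runs through the constituents of the reduction, with multiplicity. The left side is at most one by [AGRS] and [Wa1]. This proves part 1.

Part 2 follows from the same formula, Lemma 6.1.1 and Theorem 5.2.1(3). ∎

Now let $W\subset V$ have odd codimension $2r+1$, with $W^\perp$ the sum of a line and $r$ hyperbolic planes. Let $(B,\xi)$ be the Bessel subgroup and character of [GGP, §12]. We define resonance as before.

**Corollary 6.1.3.** *Let $\bar\pi=\bar\pi_1\boxtimes\bar\pi_2$ be an irreducible non-resonant representation of $U(V)\times U(W)$ over $k$. Then $H_i(B,\bar\pi\otimes\xi^{-1})$ vanishes for $i>0$, and has dimension at most one for $i=0$.*

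*Proof.* Embed $V$ with codimension one in the sum $V^+$ of $W$ and $r+1$ hyperbolic planes. Choose an integral cuspidal representation $\tau$ of $\mathrm{GL}_{r+1}(E)$ over $C$. Its reduction $\bar\tau$ is irreducible and cuspidal [Vi, III.1]. After an unramified twist, we may assume that $(\bar\tau\rtimes\bar\pi_2)\boxtimes\bar\pi_1$ is non-resonant.

The open-orbit computation in the proof of [GGP, Theorem 15.1] uses only the restriction of $\bar\tau$ to the mirabolic subgroup. It gives
$$I^{\rm op}(\bar\tau\boxtimes\bar\pi_2)=\text{c-Ind}_B^{U(V)}(\bar\pi_2\otimes\xi^{-1}).$$
By Lemma 4.2.1,
$$H_*(B,\bar\pi\otimes\xi^{-1})=H_*(U(V),(\bar\tau\rtimes\bar\pi_2)\otimes\bar\pi_1).$$
The vanishing now follows from Theorem 4.3.1.

Choose $\pi$ for $\bar\pi$ as in Lemma 6.1.1. The same formula holds for $\pi$ and $\tau$ over $C$. As in the proof of Theorem 6.1.2, the dimension in degree zero is therefore at most the Bessel multiplicity of $\pi$. That multiplicity is at most one [GGP, §15]. ∎

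### 6.2. The $\varepsilon$-dichotomy

We return to corank one and assume that $\ell$ is odd. This subsection, and no other, uses the following two results. Both rest on the endoscopic classification and share its hypotheses.

- The Fargues–Scholze parameter is the semisimplification of the classical one [DvHKZ, Theorem II].
- The local Gan–Gross–Prasad conjecture holds for generic $L$-packets [Wa2, MW, BP1, GI]. In particular, each generic packet has a distinguished member on some relevant pure inner form of $G$. For fixed dimensions and, in the quadratic case, fixed discriminants, that form is determined by the sign $\varepsilon(1/2)$ of the tensor product parameter, and the two signs correspond to different forms.

We use an additive character of $E$ which is trivial on $F$ in the hermitian case.

**Theorem 6.2.1.** *Let $\bar\pi$ be an irreducible non-resonant representation of $G$ over $k$. Then exactly one relevant pure inner form of $G$ carries a distinguished irreducible representation over $k$ with parameters $(\phi_{\bar\pi_1},\phi_{\bar\pi_2})$.*

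*Proof.* *Existence.* Choose $\pi$ for $\bar\pi$ as in Lemma 6.1.1. Complete its semisimple parameter by a monodromy operator in the open orbit. The resulting parameter is generic, so its packet has a distinguished member $\pi^\natural$.

Excursion operators act integrally on $\pi^\natural$, and each depth component of the centre is finite over them [DHKM, Theorem 1.7]. By (R1), $\pi^\natural$ is integral. Theorem 6.1.2 gives a distinguished constituent of its reduction.

*Uniqueness.* For an irreducible non-resonant $\pi$ over $C$, put
$$\gamma(\pi)=\gamma(1/2,\phi_{\pi_1}\otimes\phi_{\pi_2}).$$
The two $L$-factors in its definition are finite and equal. The $\gamma$-factor does not depend on the monodromy operator. So $\gamma(\pi)$ is the sign $\varepsilon(1/2)$ of the classical parameter.

Suppose that $\pi$ is distinguished, and embed it in $I(\sigma)$ with $\sigma$ cuspidal. By Theorem 4.3.1, $I(\sigma)$ is distinguished. By Proposition 4.2.2, so is every non-resonant unramified twist $I(\sigma\chi)$.

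On these twists, $\gamma$ is a rational function of $\chi$ with values $\pm1$, so it is constant. The $\chi$ for which $\sigma\chi$ is unitary are Zariski dense. For a non-resonant such $\chi$, the representation $I(\sigma\chi)$ is a sum of tempered representations, one of which is distinguished. Hence $\gamma(\pi)$ is the sign attached to the form $G$.

Now suppose that two different relevant forms carry distinguished representations over $k$ with the given parameters. By Lemma 6.1.1 and Theorem 6.1.2, these occur in the reductions of distinguished representations $\pi$ and $\pi'$ over $C$. We have just shown that $\gamma(\pi)=-\gamma(\pi')$.

On the other hand, the reduction modulo $\ell$ of a $\gamma$-factor depends only on the semisimplified reduction of the parameter [HM2, Theorem 1.1]. By non-resonance, the inverse $L$-factors involved are units at $s=1/2$. So $\gamma(\pi)$ and $\gamma(\pi')$ have the same image in $k$. This is impossible, since $\ell$ is odd. ∎

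### 6.3. Resonant examples

Take $G_1=\mathrm{PGL}_2(F)$ and let $G_2$ be a maximal torus, with $\pi_2$ trivial and $\ell$ odd. The trivial and Steinberg representations of $G_1$ are then resonant, and the conclusions of §§4–6 can fail for them.

1. If $G_2=F^\times$, then $H_1(H,\mathbf 1)\ne0$ over every coefficient field.

2. Let $G_2$ be unramified and anisotropic, and let $\ell\mid q+1$. Over $k$, the trivial representation has homology in every degree. It is distinguished, but the integral (5.1) is $\mathrm{vol}(H)=0$ in $k$.

3. Let $G_2=F^\times$ and let $\ell\mid q-1$. Each annulus $\varpi^j\mathcal O_F^\times$ has Haar measure zero in $k$, so the Haar measure extends invariantly to $\mathbf P^1(F)$. Together with the Dirac measures at $0$ and $\infty$, this gives a three-dimensional space of invariant distributions. Since $C^\infty(\mathbf P^1(F),k)=\mathbf 1\oplus\mathrm{St}$, the Steinberg representation has multiplicity two. Compare [SeV].

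## References

[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, *Multiplicity one theorems*, Ann. of Math. 172 (2010).

[BDK] J. Bernstein, P. Deligne, D. Kazhdan, *Trace Paley–Wiener theorem for reductive $p$-adic groups*, J. Analyse Math. 47 (1986).

[BP1] R. Beuzart-Plessis, *La conjecture locale de Gross–Prasad pour les représentations tempérées des groupes unitaires*, Mém. Soc. Math. Fr. 149 (2016).

[BP2] R. Beuzart-Plessis, *A local trace formula for the Gan–Gross–Prasad conjecture for unitary groups: the archimedean case*, Astérisque 418 (2020).

[Br] M. Broué, *On Scott modules and $p$-permutation modules*, Proc. Amer. Math. Soc. 93 (1985).

[CaF] L. Cai, Y. Fan, *Families of canonical local periods on spherical varieties*, arXiv:2107.05921.

[CS] K. Y. Chan, G. Savin, *A vanishing Ext-branching theorem for $(\mathrm{GL}_{n+1}(F),\mathrm{GL}_n(F))$*, Duke Math. J. 170 (2021).

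[Ch] R. Chen, *Ext-analogues of Gan–Gross–Prasad models vanish for tempered representations*, arXiv:2303.12619.

[CoF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II*, arXiv:2609.16387.

[Da] J.-F. Dat, *Finitude pour les représentations lisses de groupes $p$-adiques*, J. Inst. Math. Jussieu 8 (2009).

[DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Finiteness for Hecke algebras of $p$-adic groups*, J. Amer. Math. Soc. 37 (2024).

[Di] D. Disegni, *Local Langlands correspondence, local factors, and zeta integrals in analytic families*, J. London Math. Soc. 101 (2020).

[DvHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

[EH] M. Emerton, D. Helm, *The local Langlands correspondence for $\mathrm{GL}_n$ in families*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[Fe] T. Feng, *Modular functoriality in the Local Langlands Correspondence*, arXiv:2312.12542 (2026 version, valid for all $\ell\ne p$).

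[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GGP] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

[GI] W. T. Gan, A. Ichino, *The Gross–Prasad conjecture and local theta correspondence*, Invent. Math. 206 (2016).

[Ha] R. N. Harris, *The refined Gross–Prasad conjecture for unitary groups*, Int. Math. Res. Not. (2014).

[HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).

[HM1] D. Helm, G. Moss, *Converse theorems and the local Langlands correspondence in families*, Invent. Math. 214 (2018).

[HM2] D. Helm, G. Moss, *Deligne–Langlands gamma factors in families*, arXiv:1510.08743.

[II] A. Ichino, T. Ikeda, *On the periods of automorphic forms on special orthogonal groups and the Gross–Prasad conjecture*, Geom. Funct. Anal. 19 (2010).

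[Lu] Z. Luo, *A local trace formula for the local Gan–Gross–Prasad conjecture for special orthogonal groups*, arXiv:2009.13947.

[MS] A. Mínguez, V. Sécherre, *Représentations lisses modulo $\ell$ de $\mathrm{GL}_m(D)$*, Duke Math. J. 163 (2014).

[MW] C. Mœglin, J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les groupes spéciaux orthogonaux: le cas général*, Astérisque 347 (2012).

[Pr] D. Prasad, *Ext-analogues of branching laws*, Proc. ICM 2018.

[SeV] V. Sécherre, C. G. Venketasubramanian, *Modular representations of $\mathrm{GL}(n)$ distinguished by $\mathrm{GL}(n-1)$ over a $p$-adic field*, Int. Math. Res. Not. (2017).

[SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).

[TV] D. Treumann, A. Venkatesh, *Functoriality, Smith theory, and the Brauer homomorphism*, Ann. of Math. 183 (2016).

[Vi] M.-F. Vignéras, *Représentations $\ell$-modulaires d'un groupe réductif $p$-adique avec $\ell\ne p$*, Progr. Math. 137 (1996).

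[Wa1] J.-L. Waldspurger, *Une variante d'un résultat de Aizenbud, Gourevitch, Rallis et Schiffmann*, Astérisque 346 (2012).

[Wa2] J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les représentations tempérées des groupes spéciaux orthogonaux*, Astérisque 347 (2012).
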